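# Real zeros of a higher derivative of a real meromorphic function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let f be a real meromorphic function in the plane and let k ≥ 3. We prove that if f and f^(k) have finitely many non-real zeros, then f has finitely many poles. If they have only real zeros, then f is entire or is a rational function of an explicit form. Nothing is assumed about the growth of f or about the location or multiplicities of its poles. Consequently Hinkkanen's classification of the meromorphic functions all of whose derivatives have only real zeros needs only finitely many derivatives. For real functions three suffice, and this is sharp. The method also proves the Hellerstein–Shen–Williamson conjecture.

## 1. Introduction

A meromorphic function in ℂ is *real* if it maps ℝ into ℝ ∪ {∞}. If f is real entire, and f and f^(k) have only real zeros for one k ≥ 2, then f belongs to the Laguerre–Pólya class. For k = 2 this was Wiman's conjecture, proved in [LO, SS, BEL]. For k ≥ 3 it is due to Edwards and Hellerstein [EH] and Langley [L1].

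For functions with poles, the general result is due to Hinkkanen.

**Theorem H** ([H]). *Let f be meromorphic and not entire, and let f^(j) have only real zeros for every j ≥ 0. Then, for some real a ≠ 0 and b, the function f(az+b) is a constant multiple of one of*

$$\frac{A(z)}{z^n},\qquad \frac{A(z)}{(z^2+1)^n},\qquad \frac1{(z-i)^n},\qquad \frac{z-\alpha}{z-i}.$$

*Here α is real, and A is a polynomial with only real zeros whose degree exceeds that of the denominator by at most one.*

The proof uses infinitely many derivatives, through Pólya's shire theorem, to bound the number of poles. This leaves the problem of whether finitely many derivatives suffice. Langley [L5] showed that 0 ≤ j ≤ 9 suffices when f is not a constant multiple of a real function.

To my knowledge the real case has remained open. The known results for higher derivatives need extra hypotheses, for example:

- f has finitely many poles [L1];
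- f has finite order and f′ has finitely many zeros [L2];
- f is the reciprocal of a real entire function with real zeros [L3];
- f maps the upper half-plane into itself [L4, Theorem 1.4].

For real f such that f, f′, f″, f‴ have only real zeros, [L3] estimates the frequency of the non-real poles.

We settle the real case using a single derivative.

**Theorem 1.** *Let f be a real meromorphic function with at least one pole and finitely many non-real zeros, and let k ≥ 3.*

*(a) If f^(k) has finitely many non-real zeros, then f has finitely many poles.*

*(b) If f^(k) has only real zeros, then*

$$f=\frac AB,\qquad B=(z-a)^n\ \text{ or }\ B=((z-a)^2+b^2)^n,\qquad \deg A\le \deg B+k-1, \tag{1}$$

*where A is a real polynomial and a, b ∈ ℝ.*

In (a), f then has finite order by [L1]. Together with the entire case, (b) shows that a real transcendental *meromorphic* function for which f and f^(k) have only real zeros, for one k ≥ 3, is in the Laguerre–Pólya class.

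**Corollary 2.** *The conclusion of Theorem H holds if f^(j) has only real zeros for 0 ≤ j ≤ 9. If f is real, it suffices that f, f″ and f‴ have only real zeros.*

The function tan z shows that Theorem 1 fails for k = 2, and that the third derivative is needed in Corollary 2. The number 9 comes from [L5] and is not claimed to be sharp.

As a by-product we obtain a conjecture of Hellerstein, Shen and Williamson [HSW].

**Theorem 3.** *Let f be a real transcendental meromorphic function with at least one pole. Suppose that all its poles are real and simple, and that f, f′, f″ have only real zeros. Then f(z) = C tan(az+b) + Dz + E with real constants.*

This was known when f′ omits a finite value ([HSW, HR] and the further papers listed in [L7, §1]), and we use that case. Other special cases are in [L4, L6, L7].

**Method.** We follow the strategy of [L4, §7], which builds on [SS, BEL]. There a bound for the Tsuji characteristic of f′/f controls the non-real singularities of an auxiliary function. The upper half-plane then splits into pieces that are mapped conformally onto half-planes, and one counts the poles on their boundaries.

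In [L4] the auxiliary function is z − f/f′. We use instead the primitives of S f^(k), for all real polynomials S of degree less than k. There are two new steps.

1. A subharmonic function, modelled on Ahlfors' proof of the Schwarz lemma, shows that one polynomial governs all non-real asymptotic values of these primitives.
2. Infinitely many poles force a level curve of one primitive along which the imaginary part of another is strictly monotone. For k ≥ 3 the two primitives can be chosen so that this contradicts step 1.

## 2. Preliminaries

Write z = x + iy, let H be the upper half-plane, and put Λ_δ = {δ ≤ arg z ≤ π − δ}. A path in H *tends to ∂H* if it eventually leaves every compact subset of H. Asymptotic values are always taken along paths in H tending to ∞. The letter C denotes positive constants.

Throughout we assume:

**(S)** f is real meromorphic with at least one pole, k ≥ 2, and f and f^(k) have finitely many non-real zeros. If k = 2, then f also has finitely many non-real poles.

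We use three known facts.

**(A) The Tsuji characteristic.** The meromorphic functions in ℂ whose Tsuji characteristic in H is O(log r) form a field 𝒯. It contains the rational functions and is closed under differentiation [GO]. Under (S) we have f′/f ∈ 𝒯 [L4, Lemma 2.1], and hence f^(j)/f ∈ 𝒯 for all j. By a lemma of Levin and Ostrovskii ([LO]; see [L4, Lemma 2.2]), every G ∈ 𝒯 satisfies

$$\int_R^\infty\!\!\int_0^\pi \log^+|G(re^{i\theta})|\,d\theta\,\frac{dr}{r^3}=O\Big(\frac{\log R}{R}\Big). \tag{2}$$

**(B) Normality** [BL]. Let k ≥ 2. If G ranges over the meromorphic functions in a disc such that G and G^(k) have no zeros, then the functions G′/G form a normal family.

**(C) The Schwarz–Pick lemma.** A holomorphic map φ: H → H satisfies

$$|\varphi'(\omega)|\le \frac{\operatorname{Im}\varphi(\omega)}{\operatorname{Im}\omega},\qquad \frac{1+|\varphi(\omega)|^2}{\operatorname{Im}\varphi(\omega)}\le C_\varphi\,\frac{1+|\omega|^2}{\operatorname{Im}\omega}. \tag{3}$$

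We now define the auxiliary functions. Let T_z be the Taylor polynomial of f at z, so that

$$T_z(X)=\sum_{j<k}\frac{f^{(j)}(z)}{j!}(X-z)^j,\qquad \frac{\partial}{\partial z}T_z(X)=f^{(k)}(z)\frac{(X-z)^{k-1}}{(k-1)!}. \tag{4}$$

For polynomials S and T of degree less than k, the expression [S,T] = Σ_{j<k} (−1)^j S^(j) T^(k−1−j) is a constant. For real S ≠ 0 of degree less than k, put

$$F_S(z)=[S,T_z]=\sum_{j<k}(-1)^jS^{(j)}(z)f^{(k-1-j)}(z),\qquad\text{so that}\qquad F_S'=Sf^{(k)}.$$

The function F_S is real and has the same set of poles as f. Its derivative has finitely many zeros in H, and F_S/F_S′ ∈ 𝒯.

Suppose F = F_S has an asymptotic value c ∉ ℝ. For 0 < ε < |Im c|, a tail of the asymptotic path lies in a component V_ε ⊂ H of {|F − c| < ε}. These components are nested and leave every compact subset of ℂ as ε → 0. They define a *singularity* of F⁻¹ over c. Two singularities are distinct if their sets V_ε are disjoint for small ε; see [N].

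## 3. Non-real asymptotic values

**Lemma 4.** *The inverse of F = F_S has at most one singularity in H over ℂ∖ℝ. If there is one, over c, then there is a path z(τ) → ∞ in H on which F → c and, for large τ,*

$$|z'(\tau)|\le C,\qquad |z|\le C\tau,\qquad y\ge \frac{|z|}{C\log|z|},\qquad |F'(z)|\le C\tau^3e^{-\tau}. \tag{5}$$

*Proof.* Given such a singularity, choose ε < |Im c|/2 so small that F′ has no zeros in the closure of V = V_ε. This closure lies in H. On V put

$$\lambda=\frac{2\varepsilon|F'|}{\varepsilon^2-|F-c|^2},\qquad w=\log\frac1{y\lambda}.$$

Thus λ|dz| is the pull-back of the hyperbolic metric of the disc D = D(c,ε). Since Δ log λ = λ², we have

$$\Delta w=y^{-2}(1-e^{-2w}).$$

Also w → −∞ at each finite boundary point of V. Hence the function U, equal to max(w,0) on V and to 0 elsewhere, is continuous and subharmonic in ℂ.

We claim that U ≢ 0. Otherwise λ ≥ 1/y on V. Any partial lift to V of a compact smooth path in D then has finite hyperbolic length in H, so it stays in a compact subset of H and can be continued. Thus F: V → D is a covering, and so a bijection. This is impossible, because the V_ε leave every compact set.

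On V we have |F| > ε, so U ≤ log⁺|F/F′| + log⁺(1/y). The circular means of U are non-decreasing, so by (2) they are O(r log r). The Poisson formula gives

$$M(r,U):=\max_{|z|=r}U=O(r\log r). \tag{6}$$

Two distinct singularities would give two such functions U₁, U₂, positive on disjoint subsets of H. Let θ_j(t) be the angular measure of {U_j > 0} on |z| = t. Then θ₁ + θ₂ ≤ π, so 1/θ₁ + 1/θ₂ ≥ 4/π. The Carleman–Tsuji estimate [T, p. 116] states that

$$\log M(2r,U_j)\ge \pi\int_{r_0}^r\frac{dt}{t\,\theta_j(t)}-O(1).$$

It gives M(2r,U₁)M(2r,U₂) ≥ r⁴/C, contrary to (6). This proves uniqueness.

The singularity is therefore isolated, and hence logarithmic [N, p. 287]. That is, there is a conformal map φ: H → V with F(φ(ω)) = c + εe^{iω}. Put z(τ) = φ(iτ). This path tends to ∞, since F ≠ c on the closure of V.

By (3), |z| ≤ |z|²/y ≤ Cτ and |z′| ≤ y/τ ≤ C. Koebe's distortion theorem gives |φ′(iτ)| ≥ τ⁻³/C, whence |F′(z)| ≤ Cτ³e^{−τ}. Consequently U(z(τ)) ≥ τ − O(log τ), and (6) yields τ ≤ C|z| log|z|. Combined with |z|²/y ≤ Cτ, this gives the lower bound for y. ∎

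**Lemma 5.** *There is η > 0, depending only on k, with the following property. If G is meromorphic in the unit disc, G and G^(k) have no zeros, and |(G^(k)/G)(0)| < η, then |G^(k)/G| < 1 for |z| ≤ 1/2.*

*Proof.* Suppose not. Take G_n violating the conclusion, such that Q_n = G_n^(k)/G_n satisfies Q_n(0) → 0. By (B) we may assume that L_n = G_n′/G_n converges spherically, locally uniformly, to a limit L.

Suppose L ≡ ∞. Then u = u_n = 1/L_n tends to 0 locally uniformly. The functions R_j = u^j G_n^(j)/G_n satisfy R₁ = 1 and R_{j+1} = R_j + uR_j′ − ju′R_j. So R_k → 1 and Q_n(0) → ∞, a contradiction.

Thus L is meromorphic, and Q_n converges to a function Q away from the poles of L. The functions 1/Q_n are holomorphic, and 1/Q_n(0) → ∞. By the maximum principle, Q has a zero on every circle |z| = ρ < 1 that avoids the poles of L. Hence Q ≡ 0, and L = T′/T for a polynomial T.

Since G_n has no zeros, the argument principle shows that T has no zeros in the disc. So L is holomorphic and Q_n → 0 locally uniformly, a contradiction. ∎

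Fix a norm on the polynomials of degree less than k. Call f **flat** if there is such a polynomial q, with at least one non-real coefficient, for which

$$\|T_z-q\|=O\big(e^{-\sqrt{|z|}/2}\big)\quad\text{as } z\to\infty \text{ in }\Lambda_\delta,\ \text{ for every }\delta>0. \tag{7}$$

In that case q is unique, and F_S → [S,q] in each Λ_δ. For example, tan z is flat for k = 2, with q = i.

**Lemma 6.** *If F_S has a non-real asymptotic value c, then f is flat and c = [S,q].*

*Proof.* By (4) and (5), T_{z(τ)} = q + O(e^{−τ/2}) for some polynomial q. Then c = [S,q], so q is not real. On the path, f(z) = T_z(z) = q(z) + o(1) is bounded away from zero. Hence v = log|f/f^(k)| satisfies v ≥ τ/2 ≥ |z|/C far out on the path.

We spread this estimate along circles. Suppose that |z| = r is large, y ≥ 2 and v(z) ≥ √r. Apply Lemma 5 to G(ω) = f(z + yω/2). It shows that v − k log(y/2) is positive and harmonic on D(z, y/4). Harnack's inequality gives

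$$v\ge v(z)/3\quad\text{on } D(z,y/8). \tag{8}$$

For each large r, take a point z_r of the path with |z_r| = r. By (5), sin(arg z_r) ≥ 1/(C log r). So the circular arc in H from z_r to any point of Λ_δ of modulus r is covered by a chain of O(log log r) discs as in (8). By induction along the chain, v ≥ r(log r)^{−C} ≥ √r on the whole arc.

On this arc, (4) and f(z) = T_z(z) give ‖∂T_z/∂z‖ ≤ Cr^{2k}e^{−√r}‖T_z‖. Since T_{z_r} = q + O(e^{−r/C}), Gronwall's inequality proves (7). ∎

Define a linear functional on the real polynomials of degree less than k by

$$\beta(S)=\operatorname{Im}[S,q]\ \text{ if } f \text{ is flat},\qquad \beta=0\ \text{ otherwise}.$$

We obtain the following principle.

**(★)** *If F_S has a finite limit along a path tending to ∂H, then the imaginary part of the limit is 0 or β(S).*

Indeed, if the path accumulates at a point of ℝ, the limit is real. Otherwise the path tends to ∞, and Lemma 6 applies.

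**Lemma 7.** *If f is flat and has finitely many non-real poles, then its real poles are unbounded both above and below.*

*Proof.* The two directions are alike. Suppose that in some half-plane Re z > x₀ > 0 the function f has no poles and only real zeros. We use the Levin–Ostrovskii factorisation [LO, BEL].

If f has infinitely many distinct zeros a₁ < a₂ < … there, choose zeros b_j ∈ (a_j, a_{j+1}) of f′ and put

$$\Psi(z)=\prod_j\frac{1-z/b_j}{1-z/a_j}.$$

This function is real meromorphic and maps H into H. If there are only finitely many such zeros, increase x₀ until there are none and put Ψ = 1. In either case |Ψ|^{±1} ≤ C|z|²/|y| for |z| ≥ 1, by (3).

The function Φ = f′/(fΨ) is real, and holomorphic for Re z > x₀. By (2), the area integral of log⁺|Φ| over r/2 < |z| < 2r is O(r³ log r). The sub-mean value inequality gives log⁺|Φ| = O(|z| log|z|) for large z with |arg z| ≤ π/4.

On the rays arg z = ±π/4 we have Φ = O(|z|), by (7). By the Phragmén–Lindelöf principle the same holds between them, so |f′/f| ≤ C|z|³/|y| there. Integration along circles, starting from these rays, gives

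$$\log|f(re^{i\theta})|\le Cr^3\log(2/|\theta|),\qquad 0<|\theta|\le\pi/4.$$

Using the sub-mean value inequality again, log⁺|f| = O(|z|³) for |arg z| ≤ π/8.

Let q̃ be q with its coefficients conjugated. By (7), z(f − q)(f − q̃) is bounded far out on the rays arg z = ±π/8. Between these rays it has order at most 3 < 4, so it is bounded there too. But on the positive axis it equals x|f(x) − q(x)|², which is at least x|Im q(x)|². This is unbounded, a contradiction. ∎

## 4. Faces, edges and bridges

In this section p = F_S, where β(S) = 0. By Lemma 6, p has no non-real asymptotic values. Let Z be the finite set of zeros of p′ in H. We use a decomposition like the "nets" of Eremenko and Gabrielov [EG].

A **face** is a component of {z ∈ H : p(z) ∈ ℂ∖ℝ}. An **edge** is a component of {z ∈ H∖Z : p(z) ∈ ℝ}.

Near any point of ℂ, the function p is a power map in a suitable local coordinate. This has the following consequences.

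- Each compact subset of ℂ meets finitely many faces and edges.
- Each edge borders exactly two faces, and p maps it homeomorphically onto an open interval.
- An end of an edge along which p has a finite limit either converges to a point of Z or tends to ∂H.

Call a face *regular* if its closure misses Z. All but finitely many faces are regular. A regular face V is mapped conformally by p onto the upper or lower half-plane; let ψ_V be the inverse map. The local form of p, together with univalence, shows that

$$\psi_V(\omega)\to z\ \text{ as }\ \omega\to p(z),\qquad\text{for every } z\in\partial V\cap\mathbb C. \tag{9}$$

In particular p is injective on ∂V ∩ ℂ, and ∂V contains at most one pole.

On any other face p has finite valence. To see this, delete the fibres over the finitely many critical values, obtaining a connected covering of a punctured half-plane. There are no asymptotic values in the half-plane and only finitely many critical points, so the monodromy about each puncture moves finitely many sheets. Transitivity forces the number of sheets to be finite. Hence every face has finitely many poles on its boundary.

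A **bridge** is an edge on which p is bounded and both of whose ends tend to ∂H.

**Lemma 8.** *(i) Let z₀ ∈ H ∪ ℝ be a pole, and suppose that all faces with z₀ on their boundary are regular. Then either one of these faces borders a bridge, or p is rational, is finite at ∞, and has no poles other than z₀ and its conjugate.*

*(ii) If f has infinitely many poles, then there are bridges lying outside any given disc.*

*Proof.* (i) Let V₁, …, V_n be these faces, and let K be the union of their closures in H. Then K contains all points of H near z₀.

If K = H, there are no other faces. Then p takes each non-real value finitely often, so it is rational. By (9) and symmetry, p is large only near z₀ and its conjugate. This is the second alternative.

Otherwise K has a boundary point z₁ ∈ H, say z₁ ∈ ∂V₁. Here z₁ ∉ Z. Also z₁ ≠ z₀, so z₁ is not a pole. Thus z₁ lies on an edge γ which separates V₁ from a face not among the V_j.

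If p were unbounded on γ, then by (9) γ would come arbitrarily close to z₀. Both of its faces would then be among the V_j. So p is bounded on γ. Since V₁ is regular, γ does not end at a point of Z. Hence γ is a bridge.

(ii) Part (i) gives a bridge for all but finitely many poles in H ∪ ℝ. A bridge borders two faces, and a regular face has at most one pole on its boundary. So there are infinitely many bridges, and only finitely many of them meet a given disc. ∎

**Lemma 9.** *Parametrise an edge as z = ψ(s), where p(ψ(s)) = s. Near a finite endpoint of the parameter interval, |ψ| and 1/|ψ| are integrable. If that end of the edge stays outside Λ_{π/6}, then |ψ|² is integrable there too.*

*Proof.* Consider a right endpoint b. For small ρ, the two open half-discs forming D(b,ρ)∖ℝ contain no point of p(Z) and no asymptotic value. So ψ extends to a holomorphic map from the slit disc D(b,ρ)∖[b, b+ρ) into H.

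The hyperbolic density of the slit disc at b − t is (ρ+t)/(2t(ρ−t)). The Schwarz–Pick lemma therefore gives

$$\Big|\frac{d}{ds}\log|\psi(s)|\Big|\le(1+o(1))\,\frac{\sin\arg\psi(s)}{2(b-s)}\qquad(s\to b-).$$

Hence |ψ|^{±1} = O((b−s)^{−2/3}). Outside Λ_{π/6} the sine is less than 1/2, and then |ψ| = O((b−s)^{−1/3}). ∎

## 5. Proofs of Theorem 1 and Corollary 2

Along an edge of p = F_S, parametrised by s = p, we have dF_{S₁} = (S₁/S) ds for any other polynomial S₁.

**Lemma 10.** *If β(1) = β(z) = 0, then p = F₁ = f^(k−1) has no bridge. Consequently, if f is not flat and f^(k) has only real zeros, then f has the form (1). Both statements hold for all k ≥ 2.*

*Proof.* Along a bridge, dF_z = ψ(s) ds. By Lemma 9, F_z has finite limits at both ends, and by (★) these limits are real. But their difference has imaginary part ∫ Im ψ ds > 0, a contradiction.

In the second statement β = 0 and Z = ∅. By Lemma 8(i), f^(k−1) is rational, is finite at ∞, and has exactly one pole in H ∪ ℝ. This gives (1). ∎

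**Proof of Theorem 1(a).** Suppose that f has infinitely many poles. Since k ≥ 3, the functional β is defined on quadratic polynomials. There are three cases.

*Case 1: β(1) = β(z) = 0.* Lemmas 8(ii) and 10 contradict each other.

*Case 2: β(1) ≠ 0.* After a real translation of the variable, β(z) = 0. Choose κ ∈ ℝ with β(z² + κ) = 0. By Lemma 8(ii), p = F_z has a bridge in the region |z|² > |κ|. Along it,

$$dF_{z^2+\kappa}=\Big(z+\frac\kappa z\Big)ds,\qquad \operatorname{Im}\Big(z+\frac\kappa z\Big)=y\Big(1-\frac{\kappa}{|z|^2}\Big)>0.$$

So Im F_{z²+κ} is strictly increasing. By Lemma 9 and (★) it tends to 0 at both ends, a contradiction.

*Case 3: β(1) = 0 and β₁ := β(z) ≠ 0.* Since β((z−t)²) = β(z²) − 2tβ₁, a real translation makes β(z²) = 0. Put

$$p=F_1,\qquad h_1=\operatorname{Im}F_z,\qquad h_2=\operatorname{Im}F_{z^2},\qquad \Lambda=\Lambda_{\pi/6}.$$

The function f is flat, so there is R ≥ 2 such that

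$$|h_1|>|\beta_1|/2>|h_2|\quad\text{on }\Lambda\cap\{|z|\ge R\}. \tag{10}$$

Take a bridge γ of p in |z| > R. Along γ,

$$dh_1=y\,ds,\qquad dh_2=2x\,dh_1.$$

By Lemma 9 and (★), h₁ has limits in {0, β₁} at both ends. These limits are distinct, so h₁ → 0 at one end. By (10), γ avoids Λ near that end.

Let γ₀ be the maximal subarc that starts at this end and avoids Λ. On γ₀ the coordinate x has constant sign, and |x| ≥ 1. So h₂ is strictly monotone on γ₀. By the last part of Lemma 9 and (★), h₂ → 0 at the starting end.

If γ₀ = γ, then h₂ → 0 at the other end for the same reason, contradicting monotonicity. Otherwise γ₀ ends at a point z* ∈ Λ. Integration along γ₀ gives |h₂(z*)| ≥ 2|h₁(z*)|, contradicting (10). ∎

**Proof of Theorem 1(b).** By (a), f has finitely many poles. By Lemma 7 it is not flat. Now apply Lemma 10. ∎

**Proof of Corollary 2.** Let f be real and not entire, and let f, f″, f‴ have only real zeros. By Theorem 1 with k = 3, f is rational. So (S) holds with k = 2, and Lemmas 7 and 10 give (1) with deg A ≤ deg B + 1. This is the conclusion of Theorem H, and the argument also covers constant multiples of real functions.

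For any other f, suppose that f^(j) has only real zeros for 0 ≤ j ≤ 9. Then [L5, Theorem 1.3] states that f is (az+b)^μ with μ ∈ ℤ, or a Möbius map, or e^{az+b} − c. Our f has a pole, has only real zeros, and is not a multiple of a real function. It therefore has one of the last two forms in Theorem H. ∎

## 6. Proof of Theorem 3

Take k = 2. By Lemma 10, f is flat, and by Lemma 7 its poles are unbounded in both directions. The functional β is non-zero, so its kernel is one-dimensional. After a real translation we are in one of two cases.

- **(I)** β(1) = 0, and 0 is not a pole. Put p = f′, g = zf′ − f and ζ = z.
- **(II)** β(z) = 0. Put p = zf′ − f, g = −f′ and ζ = −1/z.

In both cases dg = ζ dp, and Im ζ > 0 on H. Section 4 applies to p with Z = ∅, so every face is regular. In each Λ_δ the function g tends to a non-real number d. Replacing f by −f if necessary, assume Im d > 0. Put h = Im g.

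On a face V, the function h increases with Re p along each line Im p = constant. By (9), h is therefore a non-decreasing function of p on the finite boundary points of V other than the pole. On a bridge, h increases strictly from 0 to Im d, by Lemma 9 and (★).

**Step 1: the edge at a pole.** A pole z₀ ≠ 0 of f is a double pole of p. So it lies on the boundary of exactly two faces, which are separated by an edge e(z₀) ending at z₀. By Lemma 8(i), one of these faces, V, borders a bridge.

Near z₀, the boundary of V consists of part of e(z₀) and a real interval. The function p tends to +∞ along one of them and to −∞ along the other. We have h = 0 on the real interval and h > 0 on the bridge. By monotonicity, p → +∞ along e(z₀).

Since p is injective on ∂V ∩ ℂ, the image p(e(z₀)) is an interval (s(z₀), ∞) lying to the right of the image of the bridge. Hence h ≥ Im d on e(z₀). By Lemma 9, g has a finite limit as p → s(z₀) along e(z₀), and this limit is non-real. So e(z₀) runs from z₀ to ∞, and g → d along it by Lemma 6.

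**Step 2: every face has a pole on its boundary.** For non-zero poles z₁ < z₂, let Ω ⊂ H be the domain bounded by [z₁,z₂], e(z₁) and e(z₂). The poles are unbounded in both directions and the edges are locally finite, so every face lies in some such Ω.

We claim that g is bounded near ∞ in Ω. By Lemma 4, the two edges define the same singularity of g⁻¹. So for large n they can be joined by a cross-cut σ_n of Ω on which |g − d| < 1/n, and σ_n → ∞. The claim follows from the maximum principle, applied between a fixed σ_m and σ_n as n → ∞.

Now let V ⊂ Ω be a face. Along the curve ψ_V(±iτ), τ ≥ 1, we have d(Re g)/dτ = ∓ Im ζ. Harnack's inequality gives Im ζ ≥ 1/(Cτ), so g → ∞ along this curve. By the claim the curve is bounded, and hence it accumulates at a pole of p.

In particular, each Ω contains only finitely many faces.

**Step 3: case (I).** By Step 2 and (9), p is bounded near ∞ in each Ω. By Lindelöf's theorem, its limits along e(z₁) and e(z₂) agree. So s(z₀) = s₀ is independent of z₀.

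Suppose that p(z*) = s₀ for some z* ∈ H ∪ ℝ. Then z* lies on the boundary of a face V, and ψ_V(ω) → z* as ω → s₀, by (9). But V borders some e(z₀), which tends to ∞ as p → s₀. This is a contradiction.

Thus f′ omits s₀. The known case of the conjecture, quoted after Theorem 3, gives the required form of f.

**Step 4: case (II) is impossible.** We first show that g = −f′ has finitely many zeros. All of them are real, by hypothesis.

Choose δ ∈ (0, π/2) with cot δ = 8|d|/Im d. Then choose R such that |g − d| < (Im d)/2 on Λ_δ ∩ {|z| > R}. Let V be a face that misses the disc |z| ≤ R, and suppose that g vanishes at a point of ∂V.

By Steps 1 and 2, ∂V also contains points where g is arbitrarily close to d. By (9), there is a curve in V with Im p constant which starts where |g| < (Im d)/4 and ends where |g − d| < (Im d)/2. Follow it until |g − d| first equals (Im d)/2.

This subarc avoids Λ_δ. So on it Re ζ has constant sign, and |Re ζ| ≥ (cot δ) Im ζ. The increment Δg along the subarc therefore satisfies

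$$|\operatorname{Re}\Delta g|\ge\cot\delta\cdot|\operatorname{Im}\Delta g|\ge\cot\delta\cdot\frac{\operatorname{Im}d}{4}=2|d|.$$

But |Δg| ≤ |d| + (3/4) Im d < 2|d|, a contradiction.

Only finitely many faces meet |z| ≤ R. Each lies in some Ω, so its boundary meets ℝ in a bounded set. Hence f′ has finitely many zeros.

Now f/f′ ∈ 𝒯 is real and has finitely many poles, so by (2) it has order at most 1. Since f′ → −d ≠ 0 in the sectors Λ_δ, we have f/f′ = O(|z|) on the rays arg z = ±π/4, ±3π/4. By the Phragmén–Lindelöf principle, f/f′ is rational. But it vanishes at each of the infinitely many poles of f. This contradiction completes the proof. ∎
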